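\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage,hyperref}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcor}[introtheorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
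\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\WF}{\mathrm{WF}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[The M{\oe}glin--Waldspurger theorem in arbitrary characteristic]{The M{\oe}glin--Waldspurger theorem over local fields of arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Reductive group, local function field, character, generalized Whittaker model, wave front set}
\subjclass{22E50, 20G25, 22E35}

\begin{abstract}
We prove the theorem of Rodier and M{\oe}glin--Waldspurger, which relates the leading terms of a character to generalized Whittaker models, for all connected reductive groups over all non-Archimedean local fields. Bad characteristics are included. The character expansion needed to state the theorem is constructed from a recursion relation.
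\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A theorem of Rodier and M{\oe}glin--Waldspurger determines the largest generalized Whittaker models of a representation from the germ of its character. We extend it from characteristic zero to all non-Archimedean local fields, with no hypothesis on the group or on the characteristic.

Fix a non-Archimedean local field $F$, with uniformizer $\varpi$ and residue field of order $q$ and characteristic $p$. Let $G$ be the group of $F$-points of a connected reductive $F$-group, and let $\g$ be its Lie algebra. Representations are smooth, over an algebraically closed field $R$ of characteristic different from $p$. The main case is $R=\C$.

\subsection{The theorem in characteristic zero}
Suppose that $\operatorname{char}F=0$ and that $\pi$ is an irreducible complex representation. By Howe \cite{How1} and Harish-Chandra \cite{HC}, its character $\Theta_\pi$ satisfies
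$$\Theta_\pi\circ\exp=\sum_{\cO}c_\cO(\pi)\,\widehat{\mu}_\cO$$
near $0$. Here $\mu_\cO$ is the invariant measure on the nilpotent orbit $\cO\subset\g^*$. An $\mathfrak{sl}_2$-triple also attaches to $\cO$ a space of generalized Whittaker functionals on $\pi$.

\begin{theorem}[\cite{Rod1,MW,Var}]\label{thm:MW}
The set of orbits with $c_\cO(\pi)\ne0$ and the set of orbits for which $\pi$ has a non-zero generalized Whittaker functional have the same maximal elements. For a maximal $\cO$, the space of these functionals has dimension $c_\cO(\pi)$.
\end{theorem}

\subsection{A version for every characteristic}
In positive characteristic there is no exponential map. For small $p$ one also loses $\mathfrak{sl}_2$-triples and the separability of orbit maps. Already $\mathrm{SL}_2(F)$ in characteristic $2$ has uncountably many nilpotent orbits, the non-zero ones being indexed by $F^\times/F^{\times2}$. So the finite sum $\sum c_\cO\mu_\cO$ has to be replaced by a more general distribution, and the coefficient $c_\cO$ by a density.

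\begin{theorem*}[Informal version of Theorems \ref{thm:A} and \ref{thm:B}]
Over any $F$, the behaviour of the character of $\pi$ at $1$ is governed by a canonical invariant distribution $\mu_\pi$ on the nilpotent cone. The maximal parts of its support are the maximal parts on which $\pi$ has a generalized Whittaker model. Along them $\mu_\pi$ is a measure, whose density is the multiplicity of the model.
\end{theorem*}

\subsection{Notation}\label{ssec:intro.not}
Let $(\pi,V)$ be admissible and finitely generated, for instance irreducible. Fix a non-trivial smooth character $\psi:F\to R^\times$. For a lattice $\Lambda$ in an $F$-vector space, let $\Lambda^\perp$ be the lattice of functionals $\eta$ with $\psi(\eta(\Lambda))=1$.

On the side of characters we use the following notions.
\begin{itemize}
\item A \emph{chart} is an analytic map $\kappa$ from a neighbourhood of $0\in\g$ to $G$, with $\kappa(0)=1$ and $d_0\kappa=\mathrm{id}$.
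\item Put $\hat f(\eta)=\int_\g f(X)\psi(\eta(X))dX$. For a compact open $A\subset\g^*$ define $f_A$ by $\hat f_A=1_A$. For large $n$ put
$$e_n(A)=\int_\g f_A(X)\,\pi(\kappa(\varpi^nX))\,dX,\qquad m_n(A)=\dim e_n(A)V.$$
Thus $m_n(\eta+\Lambda^\perp)$ is the multiplicity in $\pi$ of the character $\kappa(\varpi^nX)\mapsto\psi(\eta(X))$ of the group $\kappa(\varpi^n\Lambda)$.
\item A sequence $\Z\to\C$ is \emph{recurrent} if its shifts span a finite-dimensional space.
\end{itemize}

On the side of Whittaker models we use the following ones.
\begin{itemize}
\item A \emph{fractional cocharacter} $\lambda$ is a rational multiple of a cocharacter defined over $F$. It has a norm $|\lambda|$ (see \S\ref{ssec:choices}) and it defines a grading $\g=\bigoplus_{i\in\Q}\g(i)$. We write $\g^*(i)$ for $\g(i)^*\subset\g^*$.
\item Let $P,P^-,U,U^-,N$ be the subgroups attached to $\lambda$, with Lie algebras $\g(\ge0)$, $\g(\le0)$, $\g(>0)$, $\g(<0)$ and $\fn=\g(\ge2)$. Put $E_\lambda=\g^*(\ge2)\cong\fn^*$.
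\item A \emph{pair} is $(\lambda,\xi)$ with $\xi\in\g^*(2)$. Composing $\psi\circ\xi$ with the natural map $N\to\g(2)$ gives a $U$-invariant character $\psi_\xi$ of $N$. The \emph{Whittaker module} $W_{\lambda,\xi}(\pi)$ is the space of $(N,\psi_\xi)$-coinvariants of $V$. It is a representation of $U$.
\item Choose Haar measures $du$ on $U$ and $dn$ on $N$, equal if $U=N$. They give measures on $U/N$ and on $\fn$, and the dual measure $d\eta$ on $E_\lambda$.
\item We say that $W=W_{\lambda,\xi}(\pi)$ has \emph{finite rank} if $W\cong\ind_H^UY$, where $N<H<U$, the group $H/N$ is compact open in $U/N$, and $\dim Y<\infty$. We then put $\rk W=\dim Y/\vol(H/N)$. If $U=N$ this is just $\dim W$.
\end{itemize}

Finally we need a substitute for nilpotent orbits.
\begin{itemize}
\item The \emph{nilpotent cone} is $\cN=\bigcup_\lambda E_\lambda$. We call $\lambda$ \emph{optimal} for $\eta$ if $\eta\in E_\lambda$ and $|\lambda|$ is minimal subject to this condition.
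\item A pair $(\lambda,\xi)$ is \emph{neutral} if $\lambda$ is optimal for $\xi$. Its \emph{piece} is $G\cdot(\xi+\g^*(>2))$, and its \emph{slice} is $\xi+\g^*(<2)$.
\item We order the pieces by the transitive closure of the following relation: $\cP\le\cP'$ if $\cP'$ meets a slice of $\cP$.
\end{itemize}
The pieces partition $\cN$ and correspond to the conjugacy classes of neutral pairs (Corollary \ref{cor:pieces}). In characteristic zero they are the nilpotent orbits with their closure order.

\subsection{Main results}
The first theorem supplies the expansion.

\begin{introtheorem}[\S\ref{sec:A}]\label{thm:A}
There is a unique $\Q$-valued distribution $\mu_\pi$ on $\g^*$ such that, for every compact open $A$, the sequence $n\mapsto\mu_\pi(\varpi^{-n}A)$ is recurrent and equals $m_n(A)$ for large $n$. It is independent of the chart, $G$-invariant, and supported in $\cN$.
\end{introtheorem}

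For $R=\C$ this says that, for every $f\in C_c^\infty(\g)$ and all large $n$,
\begin{equation}\label{eq:LCE}
\operatorname{tr}\int_\g f(X)\pi(\kappa(\varpi^nX))\,dX=\int_{\g^*}\hat f(\varpi^n\eta)\,d\mu_\pi(\eta).
\end{equation}
The second theorem is the main one.

\begin{introtheorem}[\S\ref{sec:B}]\label{thm:B}
Let $\cT(\pi)$ be the set of pieces that meet $\supp\mu_\pi$. Let $\cW(\pi)$ be the set of pieces of the neutral pairs with $W_{\lambda,\xi}(\pi)\ne0$.
\begin{enumerate}
\item The sets $\cT(\pi)$ and $\cW(\pi)$ have the same maximal elements. Such elements exist if $\pi\neq0$.
\item Suppose that the piece of the neutral pair $(\lambda,\xi)$ is one of them. Then $W_{\lambda,\xi}(\pi)$ has finite non-zero rank. Moreover, $\xi$ has a neighbourhood $\Omega$ in $\g^*(2)$ such that $(u,\eta)\mapsto u\eta$ maps $U\times(\Omega+\g^*(>2))$ homeomorphically onto an open subset of $\supp\mu_\pi$. In these coordinates
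$$\mu_\pi=\rk W_{\lambda,\xi}(\pi)\cdot du\,d\eta.$$
\item Let $(\lambda,\xi)$ be any pair in which $\lambda$ is an ordinary cocharacter. If $W_{\lambda,\xi}(\pi)\ne0$, then the piece containing $\xi$ is bounded above by one of these maximal elements.
\end{enumerate}
\end{introtheorem}

For ordinary Whittaker models we get Rodier's theorem in every characteristic.

\begin{introcor}[\S\ref{ssec:end}]\label{cor:C}
Let $N$ be the unipotent radical of a minimal parabolic subgroup. Let $\xi$ be a functional on the sum of the simple root spaces that is non-zero on each of them. Then the space of $(N,\psi_\xi)$-coinvariants of $\pi$ is finite-dimensional. It is non-zero if and only if $\xi\in\supp\mu_\pi$, and in that case its dimension is the density of $\mu_\pi$ at $\xi$.
\end{introcor}

Two features of the theory in characteristic zero are not claimed here. In \eqref{eq:LCE} the bound on $n$ depends on $f$, so this is not an identity on one fixed neighbourhood of $1$. Also, \cite{MW} computes the multiplicity for non-neutral pairs too, while for these we prove only part (3).

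\subsection{Motivation}
Theorem \ref{thm:MW} is the usual way to produce a model of finite multiplicity for a non-generic representation, and to bound the Fourier coefficients of an automorphic form by local information. One would like to have it over function fields. In the introduction to \cite{HV2}, Henniart and Vign\'eras point out what stands in the way: in characteristic $p$ an expansion in nilpotent orbital integrals may fail to exist, and at bad primes even the definition of these integrals is unclear.

\subsection{Related results}
Theorem \ref{thm:MW} is due to Rodier \cite{Rod1} for Whittaker models of split groups with $p$ large, to M{\oe}glin and Waldspurger \cite{MW} for odd $p$, and to Varma \cite{Var} for $p=2$. It was extended to covering groups by Patel \cite{Pat} and to modular coefficients by Tsai \cite{Tsa1}. Neutral and non-neutral pairs are compared in \cite{GGS}, from which we take the word ``neutral''.

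The results in positive characteristic that we know of fall into two groups.
\begin{enumerate}
\item Results for large $p$. DeBacker \cite{DeB} proves the character expansion, with an explicit range. Tsai \cite{Tsa2} defines it for modular representations through multiplicities of Moy--Prasad types, much as we do with $m_n(A)$.
\item Results for groups of type $A$. Expansions were obtained by Rodier \cite{Rod2} and Lemaire \cite{Lem}. Henniart and Vign\'eras relate the leading terms to Whittaker models for $\mathrm{GL}_n(D)$ \cite{HV1} and for $\mathrm{SL}_2$ \cite{HV2}, in every characteristic. These are the closest predecessors of Theorem \ref{thm:B}.
\end{enumerate}
Expanding a character under dilations, as in \eqref{eq:LCE}, is the approach of Barbasch and Vogan \cite{BV} for real groups. Our pieces are a rational refinement of the strata of Kempf and Hesselink \cite{Kem,Hes}. The use of these strata in place of nilpotent orbits in bad characteristic is developed by Clarke and Premet \cite{CP}, following a proposal of Lusztig.

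\subsection{Idea of the proofs}
Theorem \ref{thm:A} rests on an idea of Aizenbud, Gourevitch, Kazhdan and Sayag \cite{AGKS}. They use the Cartan decomposition to write a character as a limit of sums over a cone. The summand is a product of functions that obey recursions, and such recursions survive products and summation. The limit can then be read off from finitely many terms.

We apply this idea with the dilation parameter $n$ as an additional coordinate on the cone. In place of their formula for tempered representations we start from the resolutions of \cite{SS,MS1}, which were applied to characters in \cite{MS2}. The outcome is a recursion for $m_n(A)$ in the variable $n$. Running it backwards to $n=0$ defines $\mu_\pi(A)$. No exponential map and no finiteness of orbits is needed.

For Theorem \ref{thm:B} we approximate $(N,\psi_\xi)$ by conjugates of small compact open subgroups, as in \cite{Rod1,MW}. Those papers compare consecutive approximations by means of the form $\xi([\cdot,\cdot])$, which degenerates in bad characteristic. We use a topological fact instead. Near a maximal piece, the support is contained in a product $U\times E^\circ$, with $E^\circ$ open in $E_\lambda$, although the product map need not be an immersion. It follows that each approximation is induced from a part of the previous one. This computes both the Whittaker module and the large dilates of $\mu_\pi$. The recursion then carries the answer back to $\mu_\pi$.

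\subsection{Structure of the paper}
In \S\ref{sec:prelim} we collect facts on charts and on the building. In \S\ref{sec:cones} we prove the statement on cones, and in \S\ref{sec:A} we deduce Theorem \ref{thm:A}. In \S\ref{sec:pieces} we study the pieces. In \S\ref{sec:B} we prove Theorem \ref{thm:B} and Corollary \ref{cor:C}. Appendix \ref{sec:app} explains how to recover Theorem \ref{thm:MW}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
\begin{enumerate}
\item Tori, parabolic subgroups and cocharacters are defined over $F$. We use one letter for an algebraic group and for its group of $F$-points.
\item The symbol $\ind$ denotes compact induction. The subspace of $Y$ on which $H$ acts by the character $\chi$ is $Y^{H,\chi}$.
\item We regard a distribution as a finitely additive function of compact open sets. The coadjoint action is written $g\eta$.
\item The measure $dX$ takes values in $\Z[1/p]$. We identify the $p$-power roots of unity in $R$ with those in $\C$. Then $f_A$ may also be viewed as a complex function, and a finite-dimensional representation of a pro-$p$ group has a complex (Brauer) character.
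\end{enumerate}

\subsection{Notation and choices}\label{ssec:choices}
\begin{notation}$ $
\begin{enumerate}
\item Fix a maximal split torus $S$ and a minimal parabolic $P_0\supset S$. Let $\Phi\supset\Phi^+$ be the roots and the positive roots, and let $\alpha_1,\dots,\alpha_l$ be the simple roots.
\item Write $\g=\bigoplus_{\alpha\in\Phi\cup\{0\}}\g_\alpha=\fu_0^-\oplus\fp_0$. Put $d_\alpha=\dim\g_\alpha$ and $2\rho=\sum_{\alpha>0}d_\alpha\alpha$. Note that $\cN$ is the $G$-saturation of the annihilator of $\fp_0$. It is closed, since $G/P_0$ is compact.
\item Fix a positive definite form on $X_*(S)\otimes\Q$ that is invariant under the Weyl group. It gives a conjugation-invariant norm $|\lambda|$ on fractional cocharacters.
\item Let $\cB$ be the reduced building and $\cA$ the apartment of $S$. Take a special vertex $o$ as the origin of $\cA$, and let $\cA^+$ be the closed positive chamber. For $\nu\in X_*(S)$, the element $\nu(\varpi)^{-1}$ acts on $\cA$ as the translation by $\nu$.
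\item Let $G_\sigma$ be the parahoric subgroup of a facet $\sigma$, and put $K=G_o$. An element of $K$ that preserves $\sigma$ lies in $G_\sigma$ and fixes $\sigma$ pointwise.
\item For an integer $t\ge1$, let $\Sigma_t\subset\cB$ be the fixed point set of the Moy--Prasad group $G_{o,t}$.
\item Fix $d>0$ and $\omega_1,\dots,\omega_l\in X_*(S)$ with $\alpha_j(\omega_i)=d\delta_{ij}$.
\end{enumerate}
\end{notation}
We use \cite[\S\S20--21]{Bor} and \cite{KP} for the standard structure theory.

\subsection{Basic facts on charts}
The first lemma is standard, cf.\ \cite[Part II, Ch.~IV]{Ser}. It holds for any $F$-analytic group, and we will also apply it to $N$.

\begin{lemma}\label{lem:chart}
Let $\Lambda'\subset\Lambda$ be lattices in $\g$. For large $n$, the set $\kappa(\varpi^n\Lambda)$ is a compact open pro-$p$ subgroup. The map $X\mapsto\kappa(\varpi^nX)$ matches the normalized Haar measures and induces an isomorphism
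$$\Lambda/\Lambda'\cong\kappa(\varpi^n\Lambda)/\kappa(\varpi^n\Lambda').$$
For large $n$, two given charts yield the same groups and the same isomorphism. These are compatible with conjugation by $g$, for $n$ large uniformly in $g$ in a compact set.
\end{lemma}
\begin{proof}
In a chart, the group law is $X+Y$, a change of chart is $X$, and conjugation is $\Ad(g)X$, each up to a convergent power series of order at least $2$. On $\varpi^n\Lambda$ these errors are $O(q^{-2n})$. Hence they lie in $\varpi^n$ times any given lattice once $n$ is large.
\end{proof}

\begin{cor}\label{cor:proj}
Let $A,B\subset\g^*$ be compact open. The following hold for large $n$.
\begin{enumerate}
\item $e_n(A)$ is a projector with finite-dimensional image. It is independent of the chart and additive in $A$, and $e_n(A)e_n(B)=e_n(A\cap B)$.
\item $e_{n+1}(A)=e_n(\varpi^{-1}A)$.
\item $\pi(g)e_n(A)\pi(g)^{-1}=e_n(gA)$ for all $g$ in a given compact set.
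\item If $A\subset\eta+\Lambda^\perp$, then $\kappa(\varpi^nX)$ acts on $e_n(A)V$ by $\psi(\eta(X))$ for all $X\in\Lambda$.
\end{enumerate}
\end{cor}
\begin{proof}
Choose lattices $\Lambda_2\subset\Lambda_1$ such that the finitely many sets involved are unions of $\Lambda_1^\perp$-cosets in $\Lambda_2^\perp$. By Lemma \ref{lem:chart}, $e_n(A)$ is the sum of the isotypic projectors of those characters of $\kappa(\varpi^n\Lambda_1)$ that are indexed by $A/\Lambda_1^\perp$. All the claims follow.
\end{proof}

\begin{lemma}\label{lem:equiv}
There are maps $\epsilon_\alpha:\g_\alpha\to G$ for $\alpha\in\Phi\cup\{0\}$, with $\epsilon_0$ defined only near $0$, such that for every ordering of the factors:
\begin{enumerate}
\item $\kappa(X)=\prod_\alpha\epsilon_\alpha(X_\alpha)$ is a chart, and $s\kappa(X)s^{-1}=\kappa(\Ad(s)X)$ for $s\in S$;
\item $\kappa$ maps $\fu_0^-$ homeomorphically onto the corresponding unipotent group;
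\item for a pair $(\lambda,\xi)$ with $\lambda$ in $S$, the map $\kappa:\fn\to N$ is a homeomorphism, and $\psi_\xi(\kappa(X))=\psi(\xi(X))$ for $X\in\fn$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $H$ be a smooth connected $S$-stable subgroup that is contracted by a cocharacter of $S$. Then $F[H]$ is positively graded, with augmentation ideal $I$. An $S$-equivariant morphism $\operatorname{Lie}H\to H$ tangent to the identity is the same as an $S$-equivariant section of $I\to I/I^2$, so one exists. Any such morphism is an isomorphism: on coordinate rings it is surjective by the graded Nakayama lemma, and injective by dimension.

Apply this to the root group of $\alpha$, and restrict to $\g_\alpha$, to define $\epsilon_\alpha$. Let $\epsilon_0$ be a chart of the centralizer of $S$. This gives (1) and both homeomorphisms. The composite $\fn\to N\to\g(2)$ is $\lambda$-equivariant, and $2$ is the smallest possible weight in $\fn$. So the composite is linear, and equals the projection.
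\end{proof}

\subsection{Resolutions from the building}
Schneider and Stuhler \cite{SS} attach to a facet $\sigma$ and an integer $r\ge0$ a compact open pro-$p$ subgroup $G^{(r)}_\sigma$. The assignment is $G$-equivariant, and these groups shrink to $1$ as $r\to\infty$. Put $V_\sigma=V^{G_\sigma^{(r)}}$. Since $V$ is finitely generated, we can fix $r$ such that $V=\sum_xV_x$, where $x$ runs over the vertices.

\begin{theorem}[{\cite[Theorem 2.4]{MS1}}]\label{thm:MS}
Let $\Sigma\subset\cB$ be a finite convex subcomplex. The cellular chain complex of $\Sigma$ with coefficients $V_\sigma$ is a resolution of $V(\Sigma):=\sum_{x\in\Sigma}V_x$.
\end{theorem}

We use the Cartan decomposition in the following form.

\begin{lemma}\label{lem:cartan}$ $
\begin{enumerate}
\item The $\Sigma_t$ are finite convex $K$-stable subcomplexes, and they exhaust $\cB$.
\item The $K$-orbits of facets are represented, once each, by the facets $\sigma+\nu$. Here $\sigma$ lies in the box $\{0\le\alpha_i\le d\}\subset\cA$ and $\nu=\sum k_i\omega_i$, where $k_i\in\Z_{\ge0}$, and $k_i=0$ if $\alpha_i$ vanishes on $\sigma$.
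\item There are integers $c_{\alpha,\sigma}$ such that $\sigma+\nu\subset\Sigma_t$ if and only if $\alpha(\nu)\le t+c_{\alpha,\sigma}$ for all $\alpha\in\Phi^+$.
\item $[K:K\cap G_{\sigma+\nu}]=q^{2\rho(\nu)}[K:K\cap G_\sigma]$.
\end{enumerate}
\end{lemma}
\begin{proof}
The chamber $\cA^+$ is a fundamental domain for $K$, and the hyperplanes $\alpha_i\in d\Z$ are walls. This gives (2).

The fixed point set of a normal subgroup of $K$ is a convex $K$-stable subcomplex. The set of affine roots is stable under adding integers. Hence $\Sigma_t\cap\cA$ is defined by the inequalities $\theta\ge-t$, where $\theta$ runs over the affine roots with $\theta(o)\ge0$. This gives (1) and (3).

For (4), let $LJ$ be the standard parabolic whose Levi factor $L$ has as roots those vanishing on $\sigma$. The group $K\cap G_{\sigma+\nu}$ has the Iwahori factorization
$$(J^-\cap G_{\sigma+\nu})\,(L\cap K\cap G_\sigma)\,(J\cap K),$$
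where we used that $\nu$ is central in $L$. Only the first factor depends on $\nu$. It is the conjugate of $J^-\cap G_\sigma$ by $\nu(\varpi)^{-1}$, so its volume is multiplied by $q^{-2\rho(\nu)}$.
\end{proof}

\section{Functions on cones}\label{sec:cones}

This section is a variant of \cite[\S3]{AGKS}. Our functions change their behaviour across walls in the interior of the cone, so we need a different notion of admissibility. The point is that the resulting recursion depends on the directions of the walls and not on their positions.

\begin{definition}
A \emph{datum} $\cD$ on $\Z^m$ consists of finitely many integral linear forms $\ell$ and finitely many homomorphisms $w:\Z^m\to\Q^\times$. A function is \emph{$\cD$-admissible} if it is a finite complex linear combination of functions $w\cdot1_\Pi$. Here $w\in\cD$, and $\Pi$ is defined by finitely many inequalities $\ell\ge c$, with $\ell\in\cD$ and arbitrary $c\in\Z$.
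\end{definition}

Sums, products and pullbacks under linear maps of admissible functions are admissible. The new datum depends only on the old data and on the maps.

\subsection{Pushforward of admissible functions}
\begin{prop}\label{prop:cone}
For every datum $\cD$ on $\Z^l\times\Z\times\Z$ there is $Q\in\Q[x]$, with $Q(0)=1$, that has the following property. Let $f(k,n,t)$ be $\cD$-admissible, and suppose that
\begin{itemize}
\item $f$ is supported in $\{n\ge0,\ t\ge0,\ 0\le k_i\le t+c\}$ for some $c$;
\item for every $n$, the sum $\sum_kf(k,n,t)$ has a constant value $m(n)$ for large $t$.
\end{itemize}
Then $Q(x)\sum_{n\ge0}m(n)x^n$ is a polynomial.
\end{prop}
\begin{proof}
Multiply $f$ by the indicator function of the region in the first condition. After enlarging $\cD$ independently of $c$, we may assume that the inequalities of this region are among those defining each $\Pi$.

Let $\Pi=\{\ell_j\ge c_j\}$, and let $C=\{\ell_j\ge0\}$ be its cone. Only finitely many cones occur for a given $\cD$. For each of them fix finitely many non-zero generators $v$ of the monoid $C$. Their coordinates $n(v),t(v)$ are non-negative and not both zero.

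Gordan's lemma, applied to $\{(z,s):\ell_j(z)\ge c_js,\ s\ge0\}$, shows that $\Pi$ is a finite union of translates of $C$. So the span of $\Pi$ is a finitely generated multigraded module over a polynomial ring with variables of degrees $v$. Its Hilbert series therefore has denominator $\prod_v(1-z^v)$. Specializing, we find that
$$\prod_v\bigl(1-w(v)x^{n(v)}y^{t(v)}\bigr)\cdot\sum_{z\in\Pi}w(z)x^{n(z)}y^{t(z)}$$
is a polynomial.

Let $D(x,y)$ be the product of the factors with $n(v)>0$, over all possible $C$ and $w$. Put $\mathcal F=\sum f(k,n,t)x^ny^t$. The remaining factors are non-zero polynomials in $y$, so $D\mathcal F$ has finite degree in $x$. By the second condition, $(1-y)\mathcal F$ lies in $\C[y][[x]]$, and its value at $y=1$ is $\sum m(n)x^n$. So $Q(x)=D(x,1)$ works.
\end{proof}

\subsection{Running a recursion backwards}
\begin{lemma}\label{lem:rec}$ $
\begin{enumerate}
\item Two recurrent sequences that agree for large $n$ agree for all $n\in\Z$.
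\item Let $m(n)\in\Q$ and $Q\in\Q[x]$, with $Q(0)=1$. If $Q(x)\sum_{n\ge0}m(n)x^n$ is a polynomial, then $m$ agrees for large $n$ with a $\Q$-valued recurrent sequence.
\end{enumerate}
\end{lemma}
\begin{proof}
The shift is invertible on the span of the shifts of a recurrent sequence. Its characteristic polynomial thus has non-zero constant term, so each term of the sequence is a fixed combination of the following ones. Applying this to the difference gives (1). In (2), the recursion defined by $Q$ holds for large $n$ and can be solved for its earliest term.
\end{proof}

Note also that if $m(n)$ is recurrent, then so is $t\mapsto m(ct)$ for every integer $c$.

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

Use the chart of Lemma \ref{lem:equiv}, with the negative roots placed first. Fix $A$ and put $f=f_A$. Below, $n\ge n_0$, where $n_0\geq0$ is large in terms of $A$ and $\pi$.

\begin{enumerate}[Step 1.]
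\item \emph{$m_n(A)$ is a limit of sums over a cone.}

Let $\varphi_\sigma$ be the function on $G$ that equals the character of $V_\sigma$ at the pro-$p$ elements of $G_\sigma$, and vanishes elsewhere. It is locally constant and compactly supported, and $\varphi_{g\sigma}(x)=\varphi_\sigma(g^{-1}xg)$.

By Theorem \ref{thm:MS}, the character of $V(\Sigma_t)$ at the pro-$p$ elements of $K$ is $\sum_{\sigma\subset\Sigma_t}(-1)^{\dim\sigma}\varphi_\sigma$. For $t$ large in terms of $n$, the $K$-module $V(\Sigma_t)$ contains $e_n(A)V$. For such $t$,
$$m_n(A)=\sum_{\sigma\subset\Sigma_t}(-1)^{\dim\sigma}\int_\g f(X)\varphi_\sigma(\kappa(\varpi^nX))\,dX.$$
Let $f^K$ be the average of $f$ under $\Ad K$. Group the facets into $K$-orbits. Lemmas \ref{lem:chart} and \ref{lem:cartan} give
\begin{equation}\label{eq:sum}
m_n(A)=\sum_\sigma(-1)^{\dim\sigma}[K:K\cap G_\sigma]\sum_{\nu:\ \sigma+\nu\subset\Sigma_t}q^{2\rho(\nu)}I_\sigma(\nu,n),
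\end{equation}
with $\sigma,\nu$ as in Lemma \ref{lem:cartan}(2), and
$$I_\sigma(\nu,n)=\int_\g f^K(X)\,\varphi_\sigma\bigl(\kappa(\varpi^n\Ad(\nu(\varpi))X)\bigr)\,dX.$$

\item \emph{The summand is admissible.}

The $\alpha$-component of the argument of $\kappa$ is $\varpi^{n+\alpha(\nu)}X_\alpha$. For $\alpha\in\Phi^+\cup\{0\}$ it tends to $0$ as $n\to\infty$, uniformly in $\nu$ and in $X\in\supp f^K$. There are finitely many $\sigma$, and each $\varphi_\sigma$ is right invariant under an open subgroup. So for $n\ge n_0$ these components can be dropped:
\begin{equation}\label{eq:I}
I_\sigma(\nu,n)=\int_{\fu_0^-}f^-(X)\,\phi\bigl(\varpi^n\Ad(\nu(\varpi))X\bigr)\,dX.
\end{equation}
Here $f^-(X)=\int_{\fp_0}f^K(X+X')dX'$, and $\phi$ is the restriction of $\varphi_\sigma\circ\kappa$ to $\fu_0^-$.

Both functions lie in $C_c^\infty(\fu_0^-)=\bigotimes_{\alpha>0}C_c^\infty(\g_{-\alpha})$. Hence \eqref{eq:I} is a finite sum of products $\prod_{\alpha>0}h_\alpha(n-\alpha(\nu))$, where each factor has the form
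$$h_\alpha(j)=\int_{\g_{-\alpha}}f_\alpha(X)\phi_\alpha(\varpi^jX)\,dX.$$
Such a function is constant for $j\gg0$ and proportional to $q^{jd_\alpha}$ for $j\ll0$. It is therefore a finite linear combination of the functions $1_{j\ge c}$ and $q^{jd_\alpha}1_{j\le c}$.

Now view the summand of \eqref{eq:sum}, summed over $\sigma$, as a function of $(k,n,t)$. Extend it by zero outside the range of summation and outside $\{n\ge n_0,\ t\ge1\}$. By Lemma \ref{lem:cartan}(3) it is admissible, for a datum that depends only on $G$. It satisfies both conditions of Proposition \ref{prop:cone}.

\item \emph{Construction of $\mu_\pi$.}

By Proposition \ref{prop:cone} and Lemma \ref{lem:rec}, there is a unique recurrent sequence $\tilde m_n(A)$, $n\in\Z$, that equals $m_n(A)$ for large $n$. Put $\mu_\pi(A)=\tilde m_0(A)$. This is the only possible definition.

By Lemma \ref{lem:rec}(1), a linear identity between such sequences that holds for large $n$ holds for all $n$. So Corollary \ref{cor:proj} shows that $\mu_\pi$ is additive, independent of the chart and $G$-invariant, and that $\mu_\pi(\varpi^{-n}A)=\tilde m_n(A)$.

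\item \emph{The support.}

The Fourier transform of $f^-$ is the restriction of the Fourier transform of $f^K$ to the annihilator of $\fp_0$. If $A\cap\cN=\emptyset$, this restriction is zero. Then $m_n(A)=0$ for $n\ge n_0$, by \eqref{eq:sum} and \eqref{eq:I}. Hence $\mu_\pi(A)=0$.\qed
\end{enumerate}

\section{Nilpotent pieces}\label{sec:pieces}

\subsection{Optimal cocharacters}
The results of this subsection are versions of those of Kempf, Rousseau, Hesselink, Kirwan and Ness (see \cite{Kem,Hes,Kir,Nes}). We give the proofs, because $F$ may be imperfect and we optimize only over cocharacters defined over $F$.

Put $h(\eta)=\inf\{|\mu|:\eta\in E_\mu\}$, so that $\cN=\{h<\infty\}$. The space $E_\mu$ is stable under $P^-_\mu$. Recall that any two parabolic subgroups contain a common maximal split torus, and that the maximal split tori of a parabolic subgroup are conjugate under its $F$-points.

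\begin{lemma}\label{lem:opt}$ $
\begin{enumerate}
\item Every $\eta\in\cN$ has an optimal cocharacter. As $\eta$ varies, these form finitely many conjugacy classes.
\item If $\mu,\mu'$ are optimal for $\eta$, then they are conjugate under $P_\mu^-$. If they lie in one split torus, they are equal.
\item The sets $\{h\ge c\}$ are open.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\mu$ in a given maximal split torus, the condition $\eta\in E_\mu$ says that $\alpha(\mu)\ge2$ for every weight $\alpha$ with $\eta|_{\g_\alpha}\ne0$. This rational polyhedron, if non-empty, has a unique point of least norm, and that point is rational. Up to conjugacy there are finitely many such polyhedra. This proves (1) and the second claim of (2).

For the first claim of (2), move $\mu$ and $\mu'$, by $P^-_\mu$ and $P^-_{\mu'}$ respectively, into a common maximal split torus of these two groups. This does not change $E_\mu$ and $E_{\mu'}$, so the second claim applies.

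Finally, $\{h<c\}$ is a finite union of sets $G\cdot E_\mu$. These are closed because $G/P_\mu^-$ is compact.
\end{proof}

\begin{lemma}\label{lem:move}
Let $(\lambda,\xi)$ be a pair. Let $\eta\in E_\mu$ lie in $\xi+\g^*(<2)$, respectively in $\xi+\g^*(>2)$. Then there are $u\in U$, respectively $u\in U^-$, and a conjugate $\mu'$ of $\mu$ lying in a split torus together with $\lambda$, such that $u\eta$ and $\xi$ belong to $E_{\mu'}$. In particular $h(\eta)\ge h(\xi)$.
\end{lemma}
\begin{proof}
In the first case, choose a maximal split torus $S'\subset P\cap P^-_\mu$. After conjugation by $P_\mu^-$ we may assume that $\mu$ lies in $S'$. There is $u\in U$ such that $uS'u^{-1}$ contains $\lambda$. Put $\mu'=u\mu u^{-1}$. Then $u\eta\in E_{\mu'}$, and $u\eta$ still lies in $\xi+\g^*(<2)$. The space $E_{\mu'}$ is graded by $\lambda$, so it contains the component $\xi$ of $u\eta$. In the second case use $P^-$ in place of $P$.
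\end{proof}

\begin{cor}\label{cor:pieces}
Let $(\lambda,\xi)$ be a pair.
\begin{enumerate}
\item For $\eta\in\xi+\g^*(>2)$, the cocharacter $\lambda$ is optimal for $\eta$ if and only if it is optimal for $\xi$.
\item If the pair is neutral and $\eta$ lies in its slice, then either $h(\eta)>|\lambda|$ or $\eta\in U\xi$.
\item The pieces partition $\cN$, and they correspond bijectively to the conjugacy classes of neutral pairs. The relation $\le$ is a partial order in which chains have bounded length.
\end{enumerate}
\end{cor}
\begin{proof}
(1) We have $h(\xi)\le h(\eta)\le|\lambda|$, which gives one implication. Suppose that $h(\xi)<|\lambda|$. By Lemma \ref{lem:move} there is $\mu'$ in a split torus with $\lambda$, such that $\xi\in E_{\mu'}$ and $|\mu'|<|\lambda|$. For small rational $\varepsilon>0$ we have $\eta\in E_{(1-\varepsilon)\lambda+\varepsilon\mu'}$. Hence $h(\eta)<|\lambda|$.

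(2) Suppose that $h(\eta)\le|\lambda|$, and apply Lemma \ref{lem:move} to an optimal $\mu$. Then $\mu'$ is optimal for $\xi$, so $\mu'=\lambda$. Thus $u\eta\in E_\lambda\cap(\xi+\g^*(<2))=\{\xi\}$.

(3) By (1) the pieces cover $\cN$, and $h$ is constant on each. Suppose that $\eta\in\xi+\g^*(>2)$, and that the same holds for a second neutral pair $(\lambda',\xi')$. By (1) and Lemma \ref{lem:opt}(2), $\lambda'=u\lambda u^{-1}$ with $u\in U^-$. Since $U^-$ preserves $\xi+\g^*(>2)$, we get $\xi'=u\xi$. Finally, by (2), $h$ increases strictly along a chain, and it takes finitely many values.
\end{proof}

\subsection{Product coordinates}
For the rest of the paper, fix an integer $b>0$ such that $b\lambda$ is an ordinary cocharacter for every optimal $\lambda$.

\begin{notation}\label{not:gamma}
Let $(\lambda,\xi)$ be a pair such that $b\lambda$ is an ordinary cocharacter.
\begin{enumerate}
\item Put $E=E_\lambda$ and $E^\circ=\{\eta\in E:h(\eta)=|\lambda|\}$. The set $E^\circ$ is open in $E$.
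\item Write $\eta=\eta_++\eta_-$ with $\eta_+\in E$ and $\eta_-\in\g^*(<2)$. The coadjoint action of $U$ on $\fn^*=E$ is denoted by $*$. It fixes $\xi$, and $(u\eta)_+=u*\eta_+$.
\item Put $a=(b\lambda)(\varpi)$. Let $\gamma$ act on $\g$ by $\varpi^{2b}\Ad(a^{-1})$, and on $\g^*$ by the contragredient operator. It acts on $\g^*(i)$ by $\varpi^{b(i-2)}$. So it fixes $\g^*(2)$, contracts $\g^*(>2)$ and expands $\g^*(<2)$.
\item Choose a compact open subgroup $U_0<U$ such that the groups $U_t=a^{-t}U_0a^t$ increase with $t\in\Z$. For example, take $\bigcap_{t\ge0}a^{-t}U'a^t$ for any compact open $U'<U$. The $U_t$ exhaust $U$ as $t\to\infty$ and shrink to $1$ as $t\to-\infty$. We have $\gamma^t(U_0\eta)=U_t\gamma^t\eta$.
\end{enumerate}
\end{notation}

\begin{lemma}\label{lem:product}
The map $(u,\eta)\mapsto u\eta$ is a homeomorphism from $U\times E^\circ$ onto its image $UE^\circ$.
\end{lemma}
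\begin{proof}
The map $G\times_{P^-}E\to\g^*$ is proper. The preimage of the open set $\{h\ge|\lambda|\}$ is $G\times_{P^-}E^\circ$. On this preimage the map is injective, by Lemma \ref{lem:opt}(2), so it is a closed embedding into $\{h\ge|\lambda|\}$. The set $U\times E^\circ$ is open in $G\times_{P^-}E^\circ$.
\end{proof}

The next lemma replaces the transversality of the Slodowy slice.

\begin{lemma}\label{lem:local}
Let $(\lambda,\xi)$ be neutral. Let $Z\subset\g^*$ be closed and stable under $U$ and $\gamma$. Suppose that the intersection of $Z$ with the slice is contained in $U\xi$. Then $Z\cap\mathcal V\subset UE^\circ$ for some open neighbourhood $\mathcal V$ of $\xi$ in $\g^*$.
\end{lemma}
\begin{proof}
Suppose instead that $\eta_j\to\xi$, with $\eta_j\in Z\smallsetminus UE^\circ$. Then $(u\eta_j)_+\to\xi$ uniformly in $u\in U_0$. For large $j$ these components lie in $E^\circ$, so the compact set $(U_0\eta_j)_-$ does not contain $0$.

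Fix a graded lattice $L\subset\g^*(<2)$. Let $k_j$ be the largest integer such that $(U_0\eta_j)_-$ meets $\gamma^{-k_j}L$, and choose $u_j\in U_0$ accordingly. Then $k_j\to\infty$. The elements $\eta_j'=\gamma^{k_j}u_j\eta_j\in Z$ satisfy
$$(\eta'_j)_+\to\xi,\qquad(\eta'_j)_-\in L,\qquad(U_{k_j}\eta_j')_-\cap\gamma^{-1}L=\emptyset.$$
A limit point $\eta$ of the $\eta_j'$ lies in $Z$ and in the slice. Since $\gamma^{-1}L$ is open in $\g^*(<2)$, the set $(U\eta)_-$ does not meet it. This contradicts $\eta\in U\xi$.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

\begin{proof}[Idea of the proof]
We introduce a closed set $\WF$ that contains both $\supp\mu_\pi$ and the Whittaker data of $\pi$. To a compact open $B\subset\WF$ we attach subspaces $V_t(B)\subset V$ of dimension $\mu_\pi(\gamma^tB)$. Near a maximal piece we take for $B$ a box in the coordinates $U\times E^\circ$. The operator $\gamma$ stretches the box along $U$ and does not expand it along $E^\circ$. So $\gamma B$ is a disjoint union of $U$-translates of a sub-box, and $V_{t+1}(B)$ is an induced representation.
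\end{proof}

\subsection{The wave front set}
The following is a form of Howe's definition \cite{How2}. Let $\WF$ be the set of $\eta\in\g^*$ such that, for every compact open neighbourhood $A$ of $\eta$, we have $m_{2bt}(A)\ne0$ for infinitely many $t>0$.

\begin{lemma}\label{lem:WF}
The set $\WF$ is closed, and stable under $G$ and $\varpi^{\pm2b}$. It contains $0$ if $\pi\ne0$. If a compact open set $A$ does not meet $\WF$, then $e_{2bt}(A)=0$ for large $t$. Finally, $\supp\mu_\pi\subset\WF\subset\cN$.
\end{lemma}
\begin{proof}
The first three claims follow from the definition, Corollary \ref{cor:proj} and compactness. If $A$ does not meet $\WF$, the recurrent sequence $\mu_\pi(\varpi^{-2bt}A)$ vanishes for large $t$, hence also for $t=0$. If $A$ does not meet $\cN$, then $m_n(A)=\mu_\pi(\varpi^{-n}A)=0$ for large $n$.
\end{proof}

Call $B\subset\g^*$ \emph{measurable} if $B\cap\WF$ is compact and open in $\WF$. Then $B\cap\WF=A\cap\WF$ for some compact open $A\subset\g^*$. With Notation \ref{not:gamma}, put
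$$\mu_\pi(B)=\mu_\pi(A),\qquad V_t(B)=\pi(a^{-t})\,e_{2bt}(A)V.$$
By Lemma \ref{lem:WF}, another choice of $A$ gives the same number, and the same space for large $t$. By Corollary \ref{cor:proj} and Theorem \ref{thm:A}, for large $t$ the assignment $B\mapsto V_t(B)$ takes a given disjoint union to a direct sum, and
\begin{equation}\label{eq:rules}
\begin{gathered}
V_{t+1}(B)=V_t(\gamma B),\qquad\dim V_t(B)=\mu_\pi(\gamma^tB),\\
\pi(a^{-t}ga^t)V_t(B)=V_t(gB)\quad\text{for all $g$ in a given compact set}.
\end{gathered}
\end{equation}

\subsection{Approximation of the Whittaker module}
Conjugate $\lambda$ into $S$. Use the chart of Lemma \ref{lem:equiv}, with the roots of $N$ placed first. It satisfies $a^{-t}\kappa(\varpi^{2bt}X)a^t=\kappa(\gamma^tX)$. Let $\pr:V\to W=W_{\lambda,\xi}(\pi)$ be the projection.

\begin{lemma}\label{lem:approx}
Let $\Lambda\subset\g$ be a lattice and let $v\in V$. Then $\pr v\in\pr V_t(\xi+\Lambda^\perp)$ for large $t$. In particular, $W=0$ if $\xi\notin\WF$.
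\end{lemma}
\begin{proof}
The average of $\psi(-\xi(X))\pi(\kappa(\gamma^tX))v$ over $X\in\Lambda$ lies in $V_t(\xi+\Lambda^\perp)$. Write $X=X'+X''$ with $X'\in\fn$ and $X''\in\g(<2)$. Then $\kappa(\gamma^tX)=\kappa(\gamma^tX')\kappa(\gamma^tX'')$. The second factor tends to $1$ uniformly in $X$, so it fixes $v$ for large $t$. The first lies in $N$, and $\psi_\xi$ takes the value $\psi(\xi(X))$ on it. Hence the average has the same image in $W$ as $v$.
\end{proof}

\subsection{The Whittaker module at a maximal piece}
\begin{prop}\label{prop:main}
Let $(\lambda,\xi)$ be neutral, with $\xi\in\WF$. Suppose that the intersection of $\WF$ with the slice is contained in $U\xi$. Then the conclusions of Theorem \ref{thm:B}(2) hold.
\end{prop}
\begin{proof}$ $
\begin{enumerate}[Step 1.]
\item \emph{Choice of a box.}

Let $\mathcal V$ be given by Lemma \ref{lem:local} for $Z=\WF$. Choose a lattice $M\subset E$ such that
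$$U_0*M=M,\qquad\gamma M\subset M,\qquad\xi+M\subset\mathcal V\cap E^\circ.$$
For instance, start from a $U_0$-stable lattice $M_0$ and take a small multiple of $\sum_{t\ge0}\gamma^tM_0$.

Put $B=U_0(\xi+M)$. By Lemma \ref{lem:product}, $B$ is compact and open in $UE^\circ$. It is contained in the open set $U_0\mathcal V$, and $\WF\cap U_0\mathcal V\subset UE^\circ$. Therefore $B$ is measurable.

For a compact open $C\subset\xi+M$ put
$$[C]=\{\eta\in B:\eta_+\in C\},\qquad V_t[C]=V_t([C]).$$
If $U_0*C=C$, then $[C]=U_0C$, and $V_t[C]$ is stable under $U_t$ for large $t$. We abbreviate $V_t(B)$ to $V_t$.

\item \emph{The action of $N$ on $V_t$.}

For a lattice $M'\subset M$ put $N_t(M')=\kappa(\gamma^tM'^\perp)$, where $M'^\perp\subset\fn$. This is the conjugate of $\kappa(\varpi^{2bt}M'^\perp)$ by $a^{-t}$. So Lemma \ref{lem:chart} shows the following for large $t$:
\begin{itemize}
\item $N_t(M')$ is a subgroup of $N\cap U_t$, of volume $\vol(\gamma^tM')^{-1}$;
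\item it is normal in $U_t$ if $U_0*M'=M'$.
\end{itemize}
By Corollary \ref{cor:proj}(4), for $X\in M'^\perp$ the element $\kappa(\gamma^tX)$ acts on $V_t[\eta+M']$ by $\psi(\eta(X))$. Hence, for large $t$,
\begin{equation}\label{eq:isotypic}
V_t=\bigoplus_{C\in(\xi+M)/M'}V_t[C]
\end{equation}
is the decomposition of $V_t$ into isotypic components under $N_t(M')$. The component of $\psi_\xi$ is $V_t[\xi+M']$.

\item \emph{A recursion for the representations $V_t$.}

Put $N_t=N_t(M)$, so that $N_{t+1}=N_t(\gamma M)$. The lattice $\gamma M$ is stable under $U_1$, hence under $U_0$. By Lemma \ref{lem:product},
$$\gamma B=U_1(\xi+\gamma M)=\bigsqcup_{u\in U_1/U_0}u\,[\xi+\gamma M].$$
Now apply \eqref{eq:rules} and Step 2. We obtain an integer $s$ such that the following holds for all $t\ge s$. The group $N_t$ is normal in $U_t$ and acts on $V_t$ by $\psi_\xi$, we have $N_t<N_{t+1}<U_t$, and
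\begin{equation}\label{eq:step}
V_{t+1}=\bigoplus_{u\in U_{t+1}/U_t}\pi(u)\,V_t^{N_{t+1},\psi_\xi}.
\end{equation}
Since $\psi_\xi$ is $U$-invariant, \eqref{eq:step} says that $V_{t+1}\cong(\ind_{U_t}^{U_{t+1}}V_t)^{N_{t+1},\psi_\xi}$. By induction, $V_t\cong(\ind_{U_s}^{U_t}V_s)^{N_t,\psi_\xi}$. Consequently, for every normal subgroup $N'$ of $U_t$ with $N_t<N'<N$,
\begin{equation}\label{eq:induced}
V_t^{N',\psi_\xi}\cong\ind_{U_sN'}^{U_t}\bigl(V_s^{N'\cap U_s,\psi_\xi}\bigr),
\end{equation}
where $N'$ acts on the inducing space by $\psi_\xi$.

\item \emph{$W$ has finite rank.}

For $t\ge s$ put $H_t=U_tN$ and $Y_t=V_t^{N\cap U_t,\psi_\xi}$. By \eqref{eq:induced},
$$\dim Y_t=[H_t:H_s]\dim Y_s.$$

We claim that $\pr$ is injective on $Y_t$. Let $0\ne v\in Y_t$. Its $\psi_\xi$-average over $N\cap U_{t+1}$ is a non-zero multiple of
$$\sum_{x\in(N\cap U_{t+1})/(N\cap U_t)}\psi_\xi(x)^{-1}\pi(x)v.$$
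The terms lie in distinct summands of \eqref{eq:step}, so this is a non-zero element of $Y_{t+1}$. Repeating the argument, we see that no average of $v$ over a group $N\cap U_{t'}$ vanishes. These groups exhaust $N$, so $\pr v\ne0$.

Averaging over $N\cap U_t$ shows that
$$\pr V_t=\pr V_t^{N_{t+1},\psi_\xi}=\pr Y_t.$$
By \eqref{eq:step}, $\pr V_t$ is therefore the $H_t$-module generated by $\pr Y_s$. Its dimension is $[H_t:H_s]\dim Y_s$, so it is $\ind_{H_s}^{H_t}Y_s$.

Finally, choose $\Lambda$ with $\WF\cap(\xi+\Lambda^\perp)\subset B$. By Lemma \ref{lem:approx}, the spaces $\pr V_t$ exhaust $W$. Thus $W\cong\ind_{H_s}^UY_s$. Put
$$w=\rk W=\dim Y_s/\vol(H_s/N).$$
This number does not depend on the presentation of $W$: two inducing subspaces generate the same $H_t$-module for large $t$, and its dimension is $w\vol(H_t/N)$.

\item \emph{The large dilates of $\mu_\pi$.}

The set $\kappa^{-1}(N\cap U_s)\subset\fn$ is compact, and the operators $\gamma^{-t}$, $t\ge0$, are uniformly bounded on $\fn$. So we can choose $M'=\varpi^cM$, $c\geq0$, such that $N_t':=N_t(M')$ contains $N\cap U_s$ for all $t\ge0$. For large $t$, \eqref{eq:induced} gives
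\begin{equation}\label{eq:small}
V_t[\xi+M']\cong\ind_{U_sN_t'}^{U_t}Y_s.
\end{equation}
We have $U_sN'_t\cap N=N_t'$, so $\vol(U_sN_t')=\vol(H_s/N)\vol(N_t')$. Hence
$$\dim V_t[\xi+M']=w\,\vol(U_t)\,\vol(\gamma^tM').$$
Since $\xi\in\WF$, the left side is non-zero for infinitely many $t$. Thus $w>0$.

Let $M''\subset M'$ be a lattice, and let $t$ be large. Every $U_t$-conjugate of $U_sN'_t$ meets $N$ in $N_t'$. By Mackey's formula, the restriction of \eqref{eq:small} to $N_t(M'')$ is a multiple of $\ind_{N_t'}^{N_t(M'')}\psi_\xi$. In view of \eqref{eq:isotypic}, the spaces $V_t[C]$, for the cosets $C$ of $M''$ in $\xi+M'$, all have the same dimension.

It follows that for every compact open $C\subset\xi+M'$ with $U_0*C=C$, and all large $t$,
\begin{equation}\label{eq:final}
\mu_\pi\bigl(\gamma^t(U_0C)\bigr)=w\,\vol(U_t)\,\vol(\gamma^tC).
\end{equation}

\item \emph{Completion of the proof.}

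The left side of \eqref{eq:final} equals $\mu_\pi(\varpi^{-2bt}U_0C)$, so it is a recurrent sequence in $t\in\Z$ by Theorem \ref{thm:A}. The right side is a geometric progression. By Lemma \ref{lem:rec}(1), \eqref{eq:final} holds for all $t\in\Z$.

Put $\Omega=(\xi+M')\cap\g^*(2)$. By Corollary \ref{cor:pieces}(1), $\Omega+\g^*(>2)\subset E^\circ$. Let $C'$ be a compact open subset of $\Omega+\g^*(>2)$. For large $k$ we have $\gamma^kC'\subset\xi+M'$ and $U_{-k}*C'=C'$. Apply \eqref{eq:final} with $C=\gamma^kC'$ and $t=-k$. We find that $U_{-k}C'$ is measurable, and that
$$\mu_\pi(U_{-k}C')=w\,\vol(U_{-k})\,\vol(C').$$
The same holds for the $U$-translates of this set.

Every compact open subset of $U\times(\Omega+\g^*(>2))$ is a finite disjoint union of such sets $uU_{-k}\times C'$. So its image in $\g^*$ is measurable, and $\mu_\pi$ assigns to the image the volume given by $w\,du\,d\eta$. As $w>0$, the image of $U\times(\Omega+\g^*(>2))$ lies in $\supp\mu_\pi\subset\WF$. Being a union of measurable sets, it is open in $\WF$, and hence in $\supp\mu_\pi$.\qedhere
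\end{enumerate}
\end{proof}

\subsection{Proof of Theorem \ref{thm:B} and Corollary \ref{cor:C}}\label{ssec:end}
\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\mathcal Z$ be the set of pieces that meet $\WF$. By Lemmas \ref{lem:WF} and \ref{lem:approx}, it contains $\cT(\pi)$, $\cW(\pi)$ and the piece in part (3). It is non-empty if $\pi\ne0$. By Corollary \ref{cor:pieces}(3), each of its elements is bounded above by a maximal one.

Let $\cP$ be maximal in $\mathcal Z$, and let $(\lambda,\xi)$ be a neutral pair for it. Some $\eta\in\xi+\g^*(>2)$ lies in $\WF$, and so does $\xi=\lim\gamma^t\eta$. By maximality, every point of $\WF$ in the slice lies in $\cP$. It then lies in $U\xi$, by Corollary \ref{cor:pieces}(2). So Proposition \ref{prop:main} applies, and in particular $\cP\in\cT(\pi)\cap\cW(\pi)$.

Therefore $\mathcal Z$, $\cT(\pi)$ and $\cW(\pi)$ have the same maximal elements. All three parts follow.
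\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
We may assume that the parabolic is $P_0$. Let $\lambda$ be the element of the rational span of the coroots with $\alpha_i(\lambda)=2$ for all $i$. Then $U=N$, and $S$ is the only maximal split torus containing $\lambda$.

By Lemma \ref{lem:move}, $h(\xi)$ is the least norm of a $\mu$ in $S$ with $\alpha_i(\mu)\ge2$ for all $i$. Since $\lambda$ is a non-negative combination of simple coroots, such a $\mu$ satisfies $(\mu-\lambda,\lambda)\ge0$, and so $|\mu|\ge|\lambda|$. Thus $(\lambda,\xi)$ is neutral.

We have $\cN=G\cdot E_\lambda$, so $h\le|\lambda|$ on $\cN$. Hence the piece of $(\lambda,\xi)$ is maximal among all pieces. If it lies in $\cT(\pi)$ or in $\cW(\pi)$, then Theorem \ref{thm:B}(2) applies. Otherwise the coinvariants vanish and $\xi\notin\supp\mu_\pi$.
\end{proof}

\appendix
\section{Comparison with the theorem in characteristic zero}\label{sec:app}

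Let $\operatorname{char}F=0$ and $R=\C$. Theorem \ref{thm:B} is worded differently from Theorem \ref{thm:MW} in three places. The following standard facts translate one into the other. They are not used in the proofs above.
\begin{enumerate}
\item The exponential map is a chart, and the span of the $\mu_\cO$ is finite-dimensional and stable under dilations. The uniqueness in Theorem \ref{thm:A} gives $\mu_\pi=\sum c_\cO(\pi)\mu_\cO$.
\item The neutral pairs are those coming from $\mathfrak{sl}_2$-triples (cf.\ \cite{CP}), and for them $\xi+\g^*(>2)=U^-\xi$. So the pieces are the nilpotent orbits. The slice is transversal to $G\xi$, and $\gamma^{-1}$ contracts it to $\xi$ while preserving nilpotent orbits. So an orbit meets the slice exactly when its closure contains $\xi$.
\item Give $U/N=\g(1)$ the self-dual measure for $\psi(\xi([\cdot,\cdot]))$. The Heisenberg representation of $U$ is induced from a character of the preimage of a self-dual compact open subgroup, so it has rank $1$. Hence $\rk W_{\lambda,\xi}(\pi)$ is its multiplicity in $W_{\lambda,\xi}(\pi)$, which is the dimension of the space of generalized Whittaker functionals. For the same choice, $du\,d\eta$ agrees at $\xi$ with the symplectic measure $\mu_\cO$.
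\end{enumerate}

\begin{thebibliography}{AGKS}

\bibitem[AGKS]{AGKS} A.~Aizenbud, D.~Gourevitch, D.~Kazhdan and E.~Sayag, \emph{Effective and explicit version of the Kazhdan -- Yom-Din formula for characters of tempered representations}, arXiv:2611.22821.

\bibitem[BV]{BV} D.~Barbasch and D.~Vogan, \emph{The local structure of characters}, J. Funct. Anal. 37 (1980).

\bibitem[Bor]{Bor} A.~Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.

\bibitem[CP]{CP} M.~Clarke and A.~Premet, \emph{The Hesselink stratification of nullcones and base change}, Invent. Math. 191 (2013).

\bibitem[DeB]{DeB} S.~DeBacker, \emph{Homogeneity results for invariant distributions of a reductive $p$-adic group}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).

\bibitem[GGS]{GGS} R.~Gomez, D.~Gourevitch and S.~Sahi, \emph{Generalized and degenerate Whittaker models}, Compos. Math. 153 (2017).

\bibitem[HC]{HC} Harish-Chandra, \emph{Admissible invariant distributions on reductive $p$-adic groups}, Univ. Lecture Ser. 16, Amer. Math. Soc., 1999.

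\bibitem[Hes]{Hes} W.~Hesselink, \emph{Uniform instability in reductive groups}, J. Reine Angew. Math. 303/304 (1978).

\bibitem[How1]{How1} R.~Howe, \emph{The Fourier transform and germs of characters (case of $\mathrm{Gl}_n$ over a $p$-adic field)}, Math. Ann. 208 (1974).

\bibitem[How2]{How2} R.~Howe, \emph{Wave front sets of representations of Lie groups}, in: Automorphic forms, representation theory and arithmetic (Bombay, 1979), Tata Inst. Fund. Res., 1981.

\bibitem[HV1]{HV1} G.~Henniart and M.-F.~Vign\'eras, \emph{Representations of $\mathrm{GL}_n(D)$ near the identity}, Proc. Lond. Math. Soc. (2024).

\bibitem[HV2]{HV2} G.~Henniart and M.-F.~Vign\'eras, \emph{Representations of $\mathrm{SL}_2(F)$}, arXiv:2404.11188.

\bibitem[Kem]{Kem} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).

\bibitem[Kir]{Kir} F.~Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton Univ. Press, 1984.

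\bibitem[KP]{KP} T.~Kaletha and G.~Prasad, \emph{Bruhat--Tits theory: a new approach}, Cambridge Univ. Press, 2023.

\bibitem[Lem]{Lem} B.~Lemaire, \emph{Int\'egrabilit\'e locale des caract\`eres tordus de $\mathrm{GL}_n(D)$}, J. Reine Angew. Math. 566 (2004).

\bibitem[MS1]{MS1} R.~Meyer and M.~Solleveld, \emph{Resolutions for representations of reductive $p$-adic groups via their buildings}, J. Reine Angew. Math. 647 (2010).

\bibitem[MS2]{MS2} R.~Meyer and M.~Solleveld, \emph{Characters and growth of admissible representations of reductive $p$-adic groups}, J. Inst. Math. Jussieu 11 (2012).

\bibitem[MW]{MW} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. 196 (1987).

\bibitem[Nes]{Nes} L.~Ness, \emph{A stratification of the null cone via the moment map}, Amer. J. Math. 106 (1984).

\bibitem[Pat]{Pat} S.~P.~Patel, \emph{A theorem of M{\oe}glin--Waldspurger for covering groups}, arXiv:1403.4875.

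\bibitem[Rod1]{Rod1} F.~Rodier, \emph{Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, in: Non-commutative harmonic analysis, Lecture Notes in Math. 466, Springer, 1975.

\bibitem[Rod2]{Rod2} F.~Rodier, \emph{Int\'egrabilit\'e locale des caract\`eres du groupe $\mathrm{GL}(n,k)$ o\`u $k$ est un corps local de caract\'eristique positive}, Duke Math. J. 52 (1985).

\bibitem[Ser]{Ser} J.-P.~Serre, \emph{Lie algebras and Lie groups}, Lecture Notes in Math. 1500, Springer, 1992.

\bibitem[SS]{SS} P.~Schneider and U.~Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES 85 (1997).

\bibitem[Tsa1]{Tsa1} C.-C.~Tsai, \emph{Local characters of mod-$\ell$ representations of a $p$-adic reductive group}, arXiv:2510.20509.

\bibitem[Tsa2]{Tsa2} C.-C.~Tsai, \emph{Local character expansion for mod-$\ell$ representations}, arXiv:2510.20510.

\bibitem[Var]{Var} S.~Varma, \emph{On a result of Moeglin and Waldspurger in residual characteristic $2$}, Math. Z. 277 (2014).

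\end{thebibliography}
\end{document}
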